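\documentclass[12pt]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{No more Veech triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\qedsymbol}{$\diamondsuit$}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}

\begin{document}
\begin{abstract}
We show that Hooper's triangle $(\frac{\pi}{12},\frac{\pi}{3},\frac{7\pi}{12})$ is the only obtuse triangle with the lattice property outside the two known infinite families. This completes the classification of lattice triangles.
\end{abstract}
\maketitle

A polygon whose angles are rational multiples of $\pi$ unfolds to a closed translation surface, on which billiard paths become straight lines \cite{ZK}. The derivatives of the orientation preserving affine automorphisms of this surface form its {\em Veech group}, and the polygon has the {\em lattice property} when this group is a lattice in $\mathrm{SL}(2,\R)$. Veech showed that billiards in such a polygon behave much as in a square. Every direction is periodic or uniquely ergodic, and the number of families of periodic paths has exact quadratic asymptotics \cite{V}.

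Hooper proved that the triangle with angles $(\frac{\pi}{12},\frac{\pi}{3},\frac{7\pi}{12})$ has the lattice property, and asked whether any obtuse example was still missing \cite{H}. We prove that none is.

\begin{theorem}
\label{thm:main}
A rational obtuse triangle has the lattice property if and only if its angles are
\begin{enumerate}
\item $(\frac{\pi}{m},\frac{\pi}{m},\frac{(m-2)\pi}{m})$ with $m\ge 5$,
\item $(\frac{\pi}{2m},\frac{\pi}{m},\frac{(2m-3)\pi}{2m})$ with $m\ge 4$, or
\item $(\frac{\pi}{12},\frac{\pi}{3},\frac{7\pi}{12})$.
\end{enumerate}
\end{theorem}

As usual, points of cone angle $2\pi$ are not marked on the unfolding. Our contribution is the ``only if'' statement. Its proof involves no computer calculation.

\section{Historical Remarks}

The first family in Theorem \ref{thm:main} is due to Veech \cite{V}, and the second to Vorobets \cite{Vo} and Ward \cite{Ward}. The acute, right, and isosceles lattice triangles were classified by Kenyon and Smillie \cite{KS} together with Puchta \cite{P}. Combining their results with Theorem \ref{thm:main} gives the whole list.

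\begin{corollary}
The rational triangles with the lattice property are exactly
\begin{enumerate}
\item the isosceles triangles with apex angle $\frac{\pi}{m}$, $m\ge3$,
\item the right triangles with an angle $\frac{\pi}{m}$, $m\ge4$,
\item the triangles with angles proportional to $(2,3,4)$, $(3,4,5)$, or $(3,5,7)$, and
\item the triangles of Theorem \ref{thm:main}.
\end{enumerate}
\end{corollary}

Most recent progress on obtuse triangles rests on a criterion of Mirzakhani and Wright \cite[Theorem 7.5]{MW}. Following an idea of McMullen \cite[Theorem 7.5]{McM03}, they compute the first derivative of the period matrix along the Teichm\"uller disk of the unfolding. Larsen, Norton, and Zykoski used this criterion to give a computer assisted proof of Theorem \ref{thm:main} for obtuse angles of at least $\frac{3\pi}{4}$, and to reduce the case of angles greater than $\frac{2\pi}{3}$ to six infinite families \cite{LNZ}. They also constructed infinitely many further families on which the criterion fails. Angdinata, Chen, Ono, Thorner, Zhang, and Zhang showed that it excludes all but a proportion $n^{-1+o(1)}$ of the obtuse triangles with denominator $n$ \cite{A}.

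The main new ingredient here is Lemma \ref{lem:periods}, which turns the vanishing of higher derivatives of the period matrix into explicit equations with rational coefficients. We use three derivatives. We also differentiate M\"oller's torsion condition \cite{Mo2}, which McMullen used for a classification in genus two \cite{McM06}. The Mirzakhani--Wright criterion detects orbit closures of rank greater than one, so it cannot exclude the triangles $(1,3,6)$ and $(1,3,8)$, which have rank one without the lattice property (see \cite{DR}). The torsion condition excludes both.

\section{Outline}

Section \ref{sect:background} describes the unfolding as a cyclic cover and states the results we quote. In section \ref{sect:periods} we derive the equations satisfied by a lattice triangle. Section \ref{sect:proof} proves the theorem. The equations leave only nearly right triangles and triangles with one very small angle. The former are handled by further use of the equations, and the latter by comparing two parallel cylinders.

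\section{Background}
\label{sect:background}

Throughout, $\Delta$ is an obtuse triangle with angles $(\frac{p\pi}{n},\frac{q\pi}{n},\frac{r\pi}{n})$ at vertices numbered $1,2,3$, where $n=p+q+r$, $\gcd(p,q,r)=1$, $p\le q$, and
$$s=r-p-q>0.$$
We write
$$(p_1,p_2,p_3)=(p,q,r),\qquad (D_1,D_2,D_3)=(2p,2q,s).$$
Congruences are modulo $n$ unless stated otherwise, a {\em unit} is an invertible residue, and $[b]$ is the least non-negative residue of $b$. Observe that $D_v\equiv 2p_v$ and $D_1+D_2+D_3=n$.

Let $(X,\omega)$ be the unfolding of $\Delta$, regarded as a Riemann surface with a holomorphic $1$-form, and let $\Sigma\subset X$ be the set of points over the vertices. A point over vertex $v$ has cone angle $2\pi p_v/g_v$, where $g_v=\gcd(p_v,n)$. It is therefore a zero of $\omega$ exactly when $p_v\nmid n$, and in this case we call $v$ {\em singular}. Vertex $3$ is always singular.

The following description is standard; see \cite[\S6]{MW}. The surface $X$ is a cyclic cover of degree $n$ of the double of $\Delta$, which is a sphere. The deck group has a generator $\tau$ with $\tau^*\omega=\zeta\omega$, where $\zeta=\exp(2\pi\sqrt{-1}/n)$. A function, form, or cohomology class has {\em weight} $b$ if $\tau^*$ multiplies it by $\zeta^b$. Let $V_b\subset H^1(X,\C)$ be the space of classes of weight $b$. We call $b$ {\em holomorphic} if $[bp]$, $[bq]$, $[br]$ are positive and have sum $n$. In that case $V_b$ is a line in $H^{1,0}(X)$ and $V_{-b}$ is its complex conjugate. All remaining weight spaces are zero. If $b$ is a unit, exactly one of $\pm b$ is holomorphic.

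Given an ordering $(i,j,l)$ of the vertices, choose the coordinate $\xi$ on the sphere which puts them at $0,\infty,-1$. For integers $B=(B_1,B_2,B_3)$ with $B_v\equiv bp_v$, set
\begin{align*}
f_B&=\xi^{B_i/n}(1+\xi)^{B_l/n} &&\text{if } B_1+B_2+B_3=0,\\
\omega_B&=\xi^{B_i/n}(1+\xi)^{B_l/n-1}\,\frac{d\xi}{n\xi} &&\text{if } B_1+B_2+B_3=n.
\end{align*}
These are meromorphic on $X$ and have weight $b$. We take the branches which are positive along one fixed lift of the positive real axis, whose endpoints we call $P_i$ and $P_j$. By the Schwarz--Christoffel formula, $\omega$ is a constant multiple of $\omega_{(p,q,r)}$.

Over the vertices $i,j,l$ we expand in powers of $y=\xi^{1/n}$, $\xi^{-1/n}$, $(1+\xi)^{1/n}$ respectively, so that $y^{g_v}$ is a local coordinate on $X$. The {\em exponent} of a function $\sum b_my^m$ or a form $\sum b_my^m\,dy/y$ is the least $m$ with $b_m\neq0$. In weight $b$, only terms with $m\equiv bp_v$ occur. Both $f_B$ and $\omega_B$ have exponent $B_v$ over $v$. With $\epsilon_i=1$ and $\epsilon_j=-1$, their expansions at $P_v$, for $v\in\{i,j\}$, are
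\begin{equation}
\label{eq:leading}
f_B=y^{B_v}\bigl(1+O(y^n)\bigr),\qquad \omega_B=\epsilon_v\,y^{B_v}\bigl(1+O(y^n)\bigr)\frac{dy}{y}.
\end{equation}

We use the lattice property through the next two theorems. The {\em modulus} of a maximal cylinder is the ratio of its height to its circumference.

\begin{theorem}[Veech \cite{V}]
\label{thm:veech}
On a surface with the lattice property, the moduli of any two parallel cylinders have rational ratio.
\end{theorem}

\begin{theorem}[M\"oller {\cite[Proposition 2.4]{Mo1}, \cite[Theorem 3.3]{Mo2}}]
\label{thm:moller}
Suppose $(X,\omega)$ has the lattice property. Let $X'$ be a surface in its $\mathrm{GL}^+(2,\R)$ orbit, identified with $X$ by the affine map.
\begin{enumerate}
\item[(a)] The plane in $H^1(X,\C)$ spanned by $\omega$ and $\bar\omega$ is defined over a number field, and each of its Galois conjugates is the sum of its intersections with $H^{1,0}(X')$ and $H^{0,1}(X')$.
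\item[(b)] Let $W$ be the sum of these conjugates. The difference of two zeros of $\omega$ is torsion in the factor of the Jacobian of $X'$ determined by $W$. That is, for each path $\gamma$ joining two zeros there is $\gamma'\in H_1(X,\Q)$ such that $\int_\gamma\Omega=\int_{\gamma'}\Omega$ for all holomorphic forms $\Omega$ on $X'$ with class in $W$.
\end{enumerate}
\end{theorem}

For our surface the conjugate planes are $V_u\oplus V_{-u}$, where $u$ is a unit. The symplectic complement of such a plane is the sum of the other weight spaces. So part (a) implies that the splitting
\begin{equation}
\label{eq:split}
H^1(X,\C)=(V_u\oplus V_{-u})\ \oplus\bigoplus_{b\not\equiv\pm u}V_b
\end{equation}
is compatible with the Hodge decomposition of every $X'$.

Finally we need a well known fact, the rational case of the study of ratios of sines in \cite{McM06}.

\begin{lemma}
\label{lem:sines}
Let $\sigma,\sigma'\in(0,\pi)$ be rational multiples of $\pi$. If $\sin\sigma/\sin\sigma'$ is a rational number greater than $1$, then $\sin\sigma=1$ and $\sin\sigma'=\frac12$.
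\end{lemma}
\begin{proof}
Let $d$ be a prime dividing the numerator of the ratio, and extend the $d$-adic valuation to $\overline{\Q}$. Since $2\sin\sigma'$ is an algebraic integer, $2\sin\sigma$ has valuation at least $1$. Up to a root of unity, $2\sin\sigma$ equals $1-\exp(2\sigma\sqrt{-1})$. This has valuation $1/(d^k-d^{k-1})$ if the exponential has order $d^k$, and valuation $0$ otherwise. Hence the order is $2$, and $\sin\sigma=1$. Then $2\sin\sigma'$ is a rational integer in $(0,2)$.
\end{proof}

\section{The Period Equations}
\label{sect:periods}

In this section we assume that $\Delta$ has the lattice property. Given a holomorphic residue $a$, not necessarily a unit, we write
$$A_v=[ap_v],\qquad E_v(k)=A_v-kD_v,\qquad \lambda_v=\frac{p_v}{p_v-D_v}.$$
Thus $\lambda_1=\lambda_2=-1$ and $\lambda_3=r/(p+q)$.

\begin{lemma}
\label{lem:periods}
Let $a$ be holomorphic, let $i\neq j$ be vertices, and let $K\ge1$ satisfy $E_i(K)+E_j(K)>-n$. Assume for $1\le k\le K$ that
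\begin{equation}
\label{eq:star}
\text{if $2k-a$ is holomorphic, then $2k\not\equiv2a$ and one of $a$, $2k-a$ is a unit.}
\end{equation}
Then there are numbers $c_1,\dots,c_K$ with the following properties for $1\le k\le K$ and $v\in\{i,j\}$.
\begin{enumerate}
\item[(i)] If $E_i(k)+E_j(k)>0$, then $c_k=0$.
\item[(ii)] If $E_v(k)<0$ and $e=-E_v(k)/p_v$, then
\begin{equation}
\label{eq:main}
\epsilon_v\binom{e}{k}\lambda_v^k+\sum_{m=1}^{k}E_v(m)\,c_m\binom{e}{k-m}\lambda_v^{k-m}=0.
\end{equation}
For $k=1$ this says that $c_1=\epsilon_v\lambda_v/p_v$.
\item[(iii)] If $E_v(1)=0$, $v$ is singular, and $a$ is a unit, then again $c_1=\epsilon_v\lambda_v/p_v$.
\end{enumerate}
\end{lemma}

The idea is to realize the affine deformations of $X$ by regluing small disks around $\Sigma$, in the manner of a Schiffer variation. All derivatives of a varying holomorphic form then become meromorphic forms on $X$ itself, and symmetry nearly determines them.

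\begin{proof}
Let $l$ be the third vertex. We use the notation of section \ref{sect:background}, and rescale so that $\omega=\omega_{(p,q,r)}$.

\smallskip
{\em Step 1: a meromorphic substitute for $\bar\omega$.} Let $\omega'=\omega_B$, where
$$B_i=p_i-D_i,\qquad B_j=p_j-D_j,\qquad B_l=p_l-D_l+n.$$
This form has weight $-1$. It has no residues, since no $p_v$ is divisible by $n$, so it defines a class in the line $V_{-1}$. The class is non-zero. Otherwise $\omega'$ would have a meromorphic primitive of weight $-1$, whose $n$th power would be a rational function of $\xi$ with order $B_v$ at each vertex and no other poles. This is impossible because $\sum B_v>0$. Therefore
$$\omega'=\kappa\bar\omega+d\varphi,$$
where $\kappa\neq0$ and $\varphi$ is a smooth function of weight $-1$ on $X\smallsetminus\Sigma$.

Near a point $P$ over $v$, let $z$ and $z'$ be the primitives of $\omega$ and $\omega'$ without constant term. Then $\varphi=z'-\kappa\bar z$. Indeed, the difference is a constant, and $\tau^{p_v}$, which fixes $P$, multiplies it by $\zeta^{-p_v}\ne1$. The function $z'/z$ has exponent $n-D_l>0$ over $l$. Over $v\in\{i,j\}$ it has exponent $-D_v$, and at $P_v$ we have
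\begin{equation}
\label{eq:ratio}
z'/z=\lambda_v\,y^{-D_v}\bigl(1+O(y^n)\bigr).
\end{equation}

\smallskip
{\em Step 2: the deformation.} For small $t\in\C$, let $X_t$ be $X$ with the complex structure in which $\omega_t=\omega+t\kappa\bar\omega$ is holomorphic. These surfaces lie in the orbit of $(X,\omega)$. They form a holomorphic family, with charts $\int\omega_t$ away from $\Sigma$, and with the chart $w^{g_v/p_v}$ at $P$, where $w=z+t\kappa\bar z$.

Let $\Omega_t$ be the unique holomorphic form on $X_t$ whose class differs from that of $\omega_A$ by an element of $H^{0,1}(X)$. It depends holomorphically on $t$.

For $x$ in a compact subset of $X\smallsetminus\Sigma$ and $t$ small enough, define a nearby point $\Psi_t(x)$ by
$$\int_x^{\Psi_t(x)}\omega_t=t\varphi(x).$$
Then $\Psi_t^*\omega_t=\omega+t\omega'$, and $\Psi_t(x)\in X_t$ depends holomorphically on $(x,t)$. On a small annulus around $P$,
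\begin{equation}
\label{eq:glue}
w\circ\Psi_t=z+tz'.
\end{equation}
Expand
$$\Psi_t^*\Omega_t=\omega_A+\sum_{k\ge1}t^k\eta_k.$$
Since the compact set was arbitrary, each $\eta_k$ is a holomorphic form on all of $X\smallsetminus\Sigma$. Its periods are those of the class $\Pi_k\in H^{0,1}(X)$ which is the coefficient of $t^k$ in the class of $\Omega_t$.

With $t'=\zeta^{-2}t$ we have $\tau^*\omega_t=\zeta\omega_{t'}$. It follows that $\tau^*\Omega_t=\zeta^a\Omega_{t'}$ and $\Psi_t\circ\tau=\tau\circ\Psi_{t'}$. Hence $\eta_k$ and $\Pi_k$ have weight $a-2k$.

\smallskip
{\em Step 3: $\Pi_k=0$ for $1\le k\le K$.} This is automatic unless $2k-a$ is holomorphic. In that case, let $u\in\{a,2k-a\}$ be a unit. The splitting \eqref{eq:split} is compatible with the Hodge decompositions of both $X$ and $X_t$. By the uniqueness of $\Omega_t$, its class stays in the summand containing $V_a$. Now $a-2k\not\equiv-a$ by \eqref{eq:star}, and $a-2k\not\equiv a$ because $a-2k$ is not holomorphic. So $V_{a-2k}$ lies in the other summand, and $\Pi_k=0$.

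We may therefore write $\eta_k=dF_k$, where $F_k$ is holomorphic on $X\smallsetminus\Sigma$ and has weight $a-2k$.

\smallskip
{\em Step 4: the functions $F_k$.} Near a point $P$ over $v$, write
$$\int_P\Omega_t=\sum_{m>0,\ k\ge0}b_{mk}\,t^kw^{m/p_v},$$
where $m$ runs over multiples of $g_v$. Applying $\tau^{p_v}$ shows that $b_{mk}=0$ unless $m\equiv(a-2k)p_v\equiv E_v(k)$. Since $m>0$ and $E_v(k)<n$, this forces $m\ge E_v(k)$. By \eqref{eq:glue}, the coefficient of $t^k$ in $(\int_P\Omega_t)\circ\Psi_t$ is the meromorphic function
\begin{equation}
\label{eq:G}
G_{P,k}=\sum_{k'=0}^{k}\ \sum_{m>0}b_{mk'}\binom{m/p_v}{k-k'}z^{m/p_v}(z'/z)^{k-k'}.
\end{equation}
It has exponent at least $E_v(k)$ for $v\in\{i,j\}$, and positive exponent for $v=l$. The difference $F_k-G_{P,k}$ is a constant. By weights this constant vanishes unless $E_v(k)\equiv0$, in which case $E_v(k)\le0$. Thus $F_k$ has exponents at least $E_i(k)$, $E_j(k)$, and $0$ over $i$, $j$, and $l$.

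Put $C_i=E_i(k)$, $C_j=E_j(k)$, and $C_l=-C_i-C_j$, so that $C_l<n$. The quotient $F_k/f_C$ has weight $0$, so it is a rational function of $\xi$. It has no pole away from $\xi=-1$, and its order there is at least $-C_l/n>-1$. It is therefore a constant $c_k$, which vanishes if $C_l<0$. This proves (i).

\smallskip
{\em Step 5: residues.} Let $v$ and $e$ be as in (ii). Since $-E_v(k)$ is a positive multiple of $g_v$, the form $w^e\Omega_t$ is holomorphic at $P_v$. Its integral around $P_v$ vanishes. Pulling back by $\Psi_t$ and taking the coefficient of $t^k$, we get
$$\sum_{m=0}^k\binom{e}{k-m}\operatorname{Res}_{P_v}\Bigl(z^e\,(z'/z)^{k-m}\,\eta_m\Bigr)=0,$$
where $\eta_0=\omega_A$. The three factors have exponents at least $-E_v(k)$, $-(k-m)D_v$, and $E_v(m)$. These numbers sum to zero, so only the terms with exactly these exponents contribute. By \eqref{eq:leading}, the coefficient of $y^{E_v(m)}dy/y$ in $\eta_m$ is $\epsilon_v$ for $m=0$ and $E_v(m)c_m$ for $m\ge1$. Together with \eqref{eq:ratio}, this gives (ii).

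\smallskip
{\em Step 6: torsion.} Suppose $a$ is a unit. As in step 3, the class of $\Omega_t$ lies in $V_a\oplus V_{-a}\subset W$. Let $\gamma$ be a path from a zero $P$ of $\omega$ to a zero $P'$. For each $t$, Theorem \ref{thm:moller}(b) gives a rational class $\gamma'$ with $\int_\gamma\Omega_t=\int_{\gamma'}\Omega_t$. Some one $\gamma'$ serves for uncountably many $t$, and hence, by analyticity, for all small $t$. Since $\Pi_1=0$,
$$0=\frac{d}{dt}\Big|_{t=0}\int_\gamma\Omega_t=(F_1-G_{P',1})-(F_1-G_{P,1}).$$
So we can choose the primitive $F_1$ to equal $G_{P,1}$ near every zero $P$. This choice has weight $a-2$, because $G_{\tau P,1}\circ\tau=\zeta^{a-2}G_{P,1}$. By \eqref{eq:G}, $G_{P,1}$ is the sum of $z'\omega_A/\omega$ and a function vanishing at $P$. If $v$ is singular and $E_v(1)=0$, evaluating at $P_v$ gives $c_1=\epsilon_v/(p_v-D_v)$. This is (iii).
\end{proof}

We now specialize to $K=1$ and $K=2$. Call a vertex $v$ {\em low} for $a$ if $A_v<D_v$, or if $A_v=D_v$ and $v$ is singular. Without the equality case, the next lemma is the Mirzakhani--Wright criterion as formulated in \cite[Proposition 2.1]{LNZ}. Its consequence for $\gcd(p,q)$ is also noted in \cite{LNZ}.

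\begin{lemma}
\label{lem:first}
A holomorphic unit $a$ with $2a\not\equiv2$ has at most one low vertex. Consequently $\gcd(p,q)=1$.
\end{lemma}
\begin{proof}
If $i$ and $j$ are low, Lemma \ref{lem:periods} with $K=1$ gives $\lambda_i/p_i+\lambda_j/p_j=0$. But no two of the numbers $-\frac1p$, $-\frac1q$, $\frac1{p+q}$ have sum zero.

The number $d=\gcd(p,q)$ is a unit. Its inverse $a$ has $A_1=p/d$ and $A_2=q/d$, so $a$ is holomorphic with two low vertices. Hence $2a\equiv2$. Then $2p/d\equiv2p$, and $d=1$ because $2p<n$.
\end{proof}

\begin{lemma}
\label{lem:second}
Let $a$ be a holomorphic unit with $2a\not\equiv2,4$. Let $(i,j,l)$ be an ordering of the vertices with $i\neq3$, $A_l<D_l$, and $D_i\le A_i<2D_i$.
\begin{enumerate}
\item[(a)] If $A_i+A_j>2(D_i+D_j)$, then $A_i=3p_i$.
\item[(b)] If $D_j\le A_j<2D_j$, then $l=3$, $A_i=3p_i$, and $A_j=3p_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
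In both cases Lemma \ref{lem:periods} applies with $K=2$. Since $E_i(1)+E_j(1)=D_l-A_l>0$, we have $c_1=0$. At a vertex $v\in\{i,j\}$ with $A_v<2D_v$, equation \eqref{eq:main} becomes
$$c_2=-\frac{\epsilon_v}{2}R_v,\qquad\text{where}\quad R_v=\frac{A_v-2D_v+p_v}{(p_v-D_v)^2}.$$
For $v\neq3$ we have $R_v=(A_v-3p_v)/p_v^2$. In case (a), $c_2=0$, so $R_i=0$.

In case (b), $R_i=-R_j$. The denominators $p^2$, $q^2$, $(p+q)^2$ are pairwise coprime, so $R_i$ is an integer. Also $-1/p_i\le R_i<1/p_i$. Thus $R_i=0$, unless $p_i=1$ and $A_i=2$, which would mean $a\equiv2$. Hence $R_i=R_j=0$. Finally $j\neq3$, since $A_3\ge s$ implies $A_3-2s+r\ge r-s>0$.
\end{proof}

\section{The Proof}
\label{sect:proof}

The triangles listed in Theorem \ref{thm:main} have the lattice property by \cite{V,Vo,Ward,H}. For the converse, assume that $\Delta$ has the lattice property. If $p=q$, then $p=q=1$ by Lemma \ref{lem:first}, and $\Delta$ is in the first family. So we assume from now on that $p<q$.

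The rest of the argument consists of three lemmas. The first reduces the problem to three cases, and the other two settle those cases. The use of units of the form $1\pm n/d$ in the first lemma is taken from \cite{LNZ}.

\begin{lemma}
\label{lem:reduce}
One of the following holds.
\begin{enumerate}
\item[(I)] $s=1$.
\item[(II)] $s=2$ and $4\mid n$.
\item[(III)] $s\ge3$, and $p$ divides both $2$ and $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v=3$ if $s\le2p$, and $v=1$ otherwise. Then $D_v$ is the least of $D_1,D_2,D_3$, and $3D_v<n$. We begin with two claims.

{\em A unit $a$ with $[ap_v]\le D_v$ is holomorphic.} If not, $-a$ is holomorphic, and its residues at the other two vertices have sum $[ap_v]\le D_v$. Both of these vertices are then low, so $2a\equiv-2$ by Lemma \ref{lem:first}. Multiplying by $p_v$ shows that $n$ divides $2[ap_v]+D_v$. This contradicts $3D_v<n$.

{\em A unit $a$ with $[ap_v]<D_v$ satisfies $2a\equiv2$.} Suppose not. We also have $2a\not\equiv4$, since $0<2(D_v-A_v)<n$. Let $i\neq3$ and $j$ be the other vertices. By Lemma \ref{lem:first}, $A_i-D_i$ and $A_j-D_j$ are non-negative. Their sum is $D_v-A_v<D_v$, so Lemma \ref{lem:second}(b) applies. It says that this sum is $p+q$, which exceeds $2p\ge D_v$. This proves the claim.

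Now let $g=g_v$, a divisor of $D_v$, and let $U$ be the set of units $a$ with $[ap_v]=g$. This is a fiber of the surjection $(\Z/n)^\times\to(\Z/\frac ng)^\times$. In particular $U$ is not empty. If $U$ has a single element and $n\not\equiv2\pmod4$, then $g=1$.

Suppose $v=3$ and $g=s$. Each $a\in U$ is holomorphic, has vertex $3$ low, and satisfies $2a\not\equiv2$ because $2s\not\equiv s$. By Lemma \ref{lem:first}, $A_1\ge D_1$ and $A_2\ge D_2$. So $A=D$, which means that $a\equiv2$. Thus $n$ is odd and $U=\{2\}$. It follows that $s=g=1$.

Suppose $v=3$ and $g<s$. Since $1\notin U$, the second claim gives $U=\{1+\frac n2\}$. This residue is a unit only if $4\mid n$, so $g=1$. Multiplying $2a\equiv2$ by $r$ gives $s=2$.

Suppose $v=1$, so that $s\ge3$. By the second claim, every $a\in U$ has $2a\equiv2$. Hence $2g\equiv2p$, so $p=g$ divides $n$, and $U$ consists of the units congruent to $1$ modulo $n/p$. If an odd prime $d$ divided $p$, one of $1\pm n/d$ would lie in $U$. If $4\mid p$ and $8\mid n$, then $1+n/4$ would lie in $U$. None of these satisfies $2a\equiv2$. So either (III) holds, or $p=4$ and $n=4f$ with $f$ odd.

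It remains to exclude the last possibility, in which $f\ge7$. The units $a=2\pm f$ have $A_1=8=D_1$, so both are holomorphic by the first claim. They satisfy $2a\not\equiv2,4$. Write $\{j,l\}=\{2,3\}$ with $D_j\le D_l$, and note that $D_l\ge2f-4>f$. As $q$ and $r$ are odd, one of the two units has
$$(A_1,A_j,A_l)=(8,\ D_j+f,\ D_l-f).$$
The other has residue $[D_j-f]$ at $j$. Since it is holomorphic, either $D_j>f$ or $8+D_j+3f<n$. For the first unit, with $i=1$, these are the hypotheses of parts (b) and (a) of Lemma \ref{lem:second} respectively. Either part gives $A_1=12$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:right}
Case {\rm(I)} does not occur. In case {\rm(II)}, $(p,q,r)$ is $(1,2,5)$ or $(1,4,7)$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:periods} three times. Each time $j=3$ and $E_3(K)=-1$, so that $e=1/r$ in the equation at vertex $3$.

In case (I), $n=2p+2q+1\ge7$. The unit $a=4$ has $A=(4p,\,2q-2p-1,\,2)$ and satisfies \eqref{eq:star} for $k\le3$. Take $i=1$ and $K=3$. For $k=1,2,3$ we have
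$$E_1(k)=2p,\ 0,\ -2p\qquad\text{and}\qquad E_3(k)=1,\ 0,\ -1.$$
Thus $c_1=0$, and $c_2$ drops out of \eqref{eq:main}. At vertex $1$ we have $e=2$, and the equation says $c_3=0$. At vertex $3$ it then says $\binom{1/r}{3}=0$, which is false.

In case (II), let $h=n/2$. Then $h$ is even, $r=h+1$, and $p+q=h-1$. Write $\{p,q\}=\{\mu,\nu\}$ with $\mu$ even and $\nu$ odd. For odd $b$,
$$(h+b)\cdot(\mu,\nu,r)\equiv(b\mu,\ h+b\nu,\ b).$$
In particular $h+1$ is a holomorphic unit, and its negative $h-1$ is not holomorphic.

Take $a=h+3$ and $K=2$. Here $2k-a$ takes the values $h-1$ and $h+1$, so \eqref{eq:star} holds whether or not $a$ is a unit. If $3\mu>n$, then $a$ is holomorphic with residues $(3\mu-n,\,h+3\nu,\,3)$. Taking $i$ to be the vertex with $p_i=\nu$, part (i) gives $c_1=c_2=0$. If $3\nu>h$, then $a$ is holomorphic with residues $(3\mu,\,3\nu-h,\,3)$. Taking $i$ to be the vertex with $p_i=\mu$, part (i) gives $c_1=0$, and \eqref{eq:main} at $i$, where $e=1$, gives $c_2=0$. In either case the equation at vertex $3$ says $\binom{1/r}{2}=0$, which is false.

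So $3\mu\le n$ and $3\nu\le h$. Since $3\mu+3\nu=n+h-3$ and $\mu$ is even, $3\mu$ is $n-2$ or $n$. In the first case $\mu=2\nu$, and the triangle is $(1,2,5)$ by Lemma \ref{lem:first}. In the second,
$$(p,q,r)=(p,\ 2p+2,\ 3p+4),\qquad p\text{ odd}.$$
For $p=1$ this is $(1,4,7)$.

Suppose $p\ge3$. Then $a=h+5$ is holomorphic, with $A=(2p-3,\,4p+4,\,5)$. Take $i=1$ and $K=3$. Now $2k-a$ takes the values $h-3$, $h-1$, $h+1$. The first is not holomorphic, because $(h-3)q\equiv0$, so \eqref{eq:star} holds. For $k=1,2,3$ we have
$$E_1(k)=-3,\ -2p-3,\ -4p-3\qquad\text{and}\qquad E_3(k)=3,\ 1,\ -1,$$
and $-4p-4>-n$. The three equations at vertex $1$ give in turn
$$c_1=-\frac1p,\qquad c_2=\frac{p-3}{2p^2},\qquad c_3=\frac{p-3}{2p^3}.$$
With $Q=p+q=3p+2$, the equation at vertex $3$ reads
$$\frac{(r-1)(2r-1)}{6Q^3}+\frac{3(r-1)}{2Q^2}\,c_1-\frac{c_2}{Q}+c_3=0.$$
Multiply by $6Q^3$. Since $Q$ is coprime to $2p$, we find that $Q$ divides $(r-1)(2r-1)$. But $r=Q+2$, so $Q$ divides $3$, a contradiction.
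\end{proof}

For the last case we exhibit cylinders with incommensurable moduli, as was done for other families in \cite{Ward} and \cite[\S10]{LNZ}. Ours come from billiard paths which meet a side perpendicularly; compare \cite{VGS}.

\begin{lemma}
\label{lem:cyl}
In case {\rm(III)}, $(p,q)=(1,2)$ and $n$ is even.
\end{lemma}
\begin{proof}
Suppose $q=2$, so that $p=1$. If $n$ were odd, vertices $2$ and $3$ would both be low for the unit $a=2$, contrary to Lemma \ref{lem:first}. So it suffices to rule out $q\ge3$. Put $\theta=2\pi/n$ and $\beta=q\pi/n$. From $q\ge3$ and $s\ge3$ we get
\begin{equation}
\label{eq:range}
0<\beta-\theta<\beta+\theta<\pi/2.
\end{equation}
Scale $\Delta$ so that the altitude from vertex $3$ has length $1$. Let $L$ be the length of the longest side, and let $\rho=1/\sin\beta$ be the distance between vertices $2$ and $3$.

The $2n$ triangles of $X$ pair off along their longest sides into $n$ kites. After a rotation we may label the kites $T_\phi$, with $\phi\in\theta\Z/2\pi\Z$, so that in $T_\phi$ the vector from vertex $2$ to vertex $1$ is $L(\sin\phi,\cos\phi)$. The kite $T_\phi$ is glued to $T_{\phi\pm p\theta}$ along its sides at vertex $1$, and to $T_{\phi\pm2\beta}$ along its sides at vertex $2$. The diagonal $d_\phi$ joining the two copies of vertex $3$ cuts $T_\phi$ into an {\em inner half}, containing vertex $1$, and an {\em outer half}. Since $p\mid n$, the inner halves fit together into $p$ regular polygons with non-singular centers. Since $p\mid2$, the segments $d_\phi$ and $d_{-\phi}$ are sides of the same polygon, and they are mirror images in its vertical axis.

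In the outer halves, we measure height from vertex $2$. The endpoints of $d_\phi$ have heights $\rho\cos(\phi\pm\beta)$. Let $0<\phi<\pi$. A rightward horizontal trajectory which reaches $d_\phi$ crosses a regular polygon and emerges from $d_{-\phi}$ at the same height. When the trajectory is developed in the plane, this crossing moves vertex $2$ to the right by $2L\sin\phi$.

Consider the heights between $\rho\cos(\beta+\theta)$ and $\rho\cos(\beta-\theta)$. By \eqref{eq:range}, they exceed both $0$ and $\rho\cos(3\beta-\theta)$. A trajectory leaving $d_{-\theta}$ at such a height therefore crosses two outer halves and reaches $d_{2\beta-\theta}$. It emerges from $d_{\theta-2\beta}$, reaches $d_\theta$ by symmetry, and closes up at $d_{-\theta}$. These trajectories fill a cylinder with a copy of vertex $3$ on each boundary. Its height is $2\sin\theta$ and its circumference is $2L(\sin\theta+\sin(2\beta-\theta))$, so its modulus is
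$$M_1=\frac{\sin\theta}{L\bigl(\sin\theta+\sin(2\beta-\theta)\bigr)}=\frac{\sin\theta}{2L\sin\beta\cos(\beta-\theta)}.$$

Next consider the heights between $\max(0,\rho\cos3\beta)$ and $\rho\cos\beta$. A trajectory leaving $d_{-2\beta}$ at such a height crosses the outer halves of $T_{-2\beta}$, $T_0$, $T_{2\beta}$, reaches $d_{2\beta}$, and closes up. This gives a second horizontal cylinder, of circumference $2L\sin2\beta$, whose top contains a copy of vertex $3$. Its modulus $M_2$ depends on where its bottom lies.

Suppose that $\beta\le\pi/6$ or $q\mid n$. Then the bottom is at height $\rho\cos3\beta$, where it meets a copy of vertex $3$. (If $q\mid n$, the outer halves form regular polygons with non-singular centers, so nothing stops the cylinder at height $0$.) The height of the cylinder is $2\sin2\beta$. Hence $M_2=1/L$ and
$$\frac{M_2}{M_1}=1+\frac{\sin(2\beta-\theta)}{\sin\theta}.$$
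The last ratio exceeds $1$, and it is rational by Theorem \ref{thm:veech}. Lemma \ref{lem:sines} gives $\theta=\pi/6$ and $\beta=\pi/3$, contrary to \eqref{eq:range}.

Otherwise $\cos3\beta<0$ and vertex $2$ is singular, so the bottom is at height $0$. Hence $M_2=1/(4L\sin^2\beta)$ and
$$\frac{M_1}{M_2}=\frac{2\sin\beta\sin\theta}{\cos(\beta-\theta)}=1-\frac{\cos(\beta+\theta)}{\cos(\beta-\theta)}.$$
Now $\cos(\beta-\theta)/\cos(\beta+\theta)$ is a rational number greater than $1$. Lemma \ref{lem:sines} gives $\cos(\beta-\theta)=1$, again contrary to \eqref{eq:range}.
\end{proof}

By Lemmas \ref{lem:reduce}, \ref{lem:right}, and \ref{lem:cyl}, either $(p,q,r)=(1,4,7)$, or $(p,q)=(1,2)$ with $n$ even. This proves Theorem \ref{thm:main}.

\begin{thebibliography}{ACO$^+$26}

\bibitem[ACO$^+$26]{A} D.~K. Angdinata, E.~Chen, K.~Ono, J.~Thorner, J.~Zhang, and J.~Zhang, \emph{On the paucity of lattice triangles}, arXiv:2603.23928 (2026).

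\bibitem[DR21]{DR} V.~Delecroix and J.~R\"uth, \emph{A new orbit closure in genus 8?}, arXiv:2110.05407 (2021).

\bibitem[Hoo13]{H} W.~P. Hooper, \emph{Another Veech triangle}, Proc. Amer. Math. Soc. \textbf{141} (2013), 857--865.

\bibitem[KS00]{KS} R.~Kenyon and J.~Smillie, \emph{Billiards on rational-angled triangles}, Comment. Math. Helv. \textbf{75} (2000), 65--108.

\bibitem[LNZ21]{LNZ} A.~Larsen, C.~Norton, and B.~Zykoski, \emph{Strongly obtuse rational lattice triangles}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:2009.00174.

\bibitem[McM03]{McM03} C.~T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem[McM06]{McM06} C.~T. McMullen, \emph{Teichm\"uller curves in genus two: torsion divisors and ratios of sines}, Invent. Math. \textbf{165} (2006), 651--672.

\bibitem[M\"ol06a]{Mo1} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

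\bibitem[M\"ol06b]{Mo2} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. \textbf{165} (2006), 633--649.

\bibitem[MW18]{MW} M.~Mirzakhani and A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018), 1--40.

\bibitem[Puc01]{P} J.-C. Puchta, \emph{On triangular billiards}, Comment. Math. Helv. \textbf{76} (2001), 501--505.

\bibitem[Vee89]{V} W.~A. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989), 553--583.

\bibitem[VGS92]{VGS} Ya.~B. Vorobets, G.~A. Galperin, and A.~M. Stepin, \emph{Periodic billiard trajectories in polygons: generating mechanisms}, Russian Math. Surveys \textbf{47} (1992), no.~3, 5--80.

\bibitem[Vor96]{Vo} Ya.~B. Vorobets, \emph{Planar structures and billiards in rational polygons: the Veech alternative}, Russian Math. Surveys \textbf{51} (1996), 779--817.

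\bibitem[War98]{Ward} C.~C. Ward, \emph{Calculation of Fuchsian groups associated to billiards in a rational triangle}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 1019--1042.

\bibitem[ZK75]{ZK} A.~N. Zemljakov and A.~B. Katok, \emph{Topological transitivity of billiards in polygons}, Mat. Zametki \textbf{18} (1975), 291--300.

\end{thebibliography}
\end{document}
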